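\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ub}{\bar u}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\title[Unipotent measures in positive characteristic]{Rigidity of unipotent invariant measures for products of $\SL_2$ over a local field of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Preliminary Notes}

\subsection*{Guiding thread}
In characteristic zero, an ergodic probability measure for a unipotent flow on a quotient $G/\Gamma$ is homogeneous, whatever the discrete subgroup $\Gamma$. This is the theorem of Ratner \cite{Ra91,Ra95}; see also Margulis and Tomanov \cite{MT94}. Its analogue in positive characteristic is a long-standing problem.

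We prove that analogue when $G$ is a product of groups $\SL_2$. There is no restriction on the characteristic, on the split unipotent group, or on $\Gamma$. The last point matters here, because most lattices of $\SL_2$ over such a field are not arithmetic, and the non-uniform ones are not even finitely generated \cite{Lu91}. We do not solve the problem for other groups $G$, and we do not treat orbit closures.

\subsection*{Perspective}
Over the reals, the rigidity of products of horocycle flows \cite{Ra83} preceded the general theorem. In positive characteristic the published results known to us are of two kinds.

In the first kind, the acting group is horospherical or close to it. Mohammadi \cite{Mo11} treats horospherical subgroups, and Ciobotaru, Finkelshtein and Sert \cite{CFS21} treat their analogues for trees. Einsiedler and Mohammadi \cite{EM12} classify joinings of two horospherical actions.

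In the second kind, the measure is assumed invariant under diagonal elements as well. Einsiedler and Ghosh \cite{EG10} treat semisimple groups in large characteristic. Mohammadi and Salehi Golsefidy \cite{MS18} treat suitable solvable groups, and hence semisimple groups, in every characteristic.

We make neither assumption. Our theorem applies, for instance, to the subgroup of the horocycle group defined by a closed subfield, and to the flow $(u(t),u(t^p),u(t+t^{p^2}))$ on a quotient of $\SL_2(k)^3$.

\section*{Introduction}

We use Ratner's polynomial divergence of nearby orbits, in the form given to it in \cite{MT94}. That method starts from a maximal unipotent algebraic subgroup preserving the measure. In characteristic $p$ the leading term of a divergence may be $c\,t^{p^j}$, which yields invariance only under a line over the subfield $k^{p^j}$. Subgroups defined over smaller and smaller subfields form infinite ascending chains, so there is no maximal one to start from.

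We get around this in two stages. First we follow two orbits only up to a power, slightly less than one, of the time at which a diagonal displacement would appear. Until then the divergence has bounded degree, and it can be measured in a space of polynomial curves (Proposition~\ref{P1}). This gives no new invariance. It does show that the curves preserving the measure form a vector space over a local field (Proposition~\ref{P2}). With this structure available, we can follow the orbits to the end and obtain a diagonal element (Proposition~\ref{P4}).

The remaining steps adapt known ideas. Proposition~\ref{P5} is an elementary ultrametric form of the entropy argument of \cite[\S9]{MT94}. The choice of transverse pairs in Section~\ref{S4} is as in \cite{Ei06}. All proofs are given in full.

\section{Hypotheses and Statement}

Let $k$ be a local field of characteristic $p>0$. Let $R=k_1\times\dots\times k_r$ be a product of finite extensions of $k$, separable or not. Put $G=\SL_2(R)=\prod_j\SL_2(k_j)$ and
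\[
u(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix},\qquad
\ub(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
a(s)=\begin{pmatrix}s&0\\0&s^{-1}\end{pmatrix}.
\]
We consider closed additive subgroups $E\subset R$ with the following property.
\begin{equation}\tag{$*$}\label{star}
\parbox{.82\linewidth}{There is a polynomial $P\in R[t_1,\dots,t_n]$, with $P(0)=0$, whose values on $k^n$ generate a dense subgroup of $E$.}
\end{equation}
A probability measure on $G/\Gamma$ is \emph{homogeneous} if it is carried by one orbit of its stabilizer in $G$.

\begin{theorem}\label{T}
Let $\Gamma$ be a discrete subgroup of $G$ and let $E$ satisfy \eqref{star}. Every probability measure on $G/\Gamma$ which is invariant and ergodic under $u(E)$ is homogeneous, and the orbit which carries it is closed.
\end{theorem}

\subsubsection*{Remarks}
\emph{i)} The theorem covers the group of $k$-points of every split unipotent $k$-subgroup of the Weil restriction of $\SL_2$ from $R$ to $k$. By Kolchin's theorem such a group is conjugate to some $u(E)$. Since its underlying variety is an affine space, $E$ satisfies \eqref{star}.

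\emph{ii)} The embeddings of $k$ in the $k_j$ are arbitrary. Even for arithmetic $\Gamma$, they need not be compatible with any global field.

By the usual suspension argument (cf.\ \cite{Wi94}), we also get discrete groups such as $u(\mathbf F_p[\theta])$, where $|\theta|>1$.

\begin{corollary}
Let $E$ satisfy \eqref{star} and let $E_0$ be a discrete cocompact subgroup of $E$. Every ergodic $u(E_0)$-invariant probability measure $\mu$ on $G/\Gamma$ is homogeneous.
\end{corollary}

\begin{proof}
Consider the measure $\int_{E/E_0}u(v)\mu\otimes\delta_{u(v+E_0)}\,dv$ on $G/\Gamma\times G/u(E_0)$. It is invariant and ergodic under the diagonal action of $u(E)$. By Theorem~\ref{T} for $R\times R$, it is carried by one orbit of its stabilizer $\hat S$. The second marginal shows that $\hat S\subset G\times u(E)$.

The group $\hat S\cap(G\times u(E_0))$ is transitive on the fibre of this orbit over the base point. It preserves $\mu$, because the displayed disintegration is continuous. Finally $\mu$ is carried by that fibre, because the orbit is $u(E)$-invariant.
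\end{proof}

Section~\ref{S2} fixes the notation and reduces the theorem to Proposition~\ref{local}. Section~\ref{S3} contains the main arguments, and Section~\ref{S4} assembles them. Lemmas on polynomials and on generic points are kept for the appendix.

\section{Notation}\label{S2}

Let $O$ be the ring of integers of $k$ and $\varpi$ a uniformizer. Put $\theta=\varpi^{-1}$ and $q=|\theta|$. We extend the absolute value to each $k_j$ and put $|x|=\max_j|x_j|$ on $R$. The norm of a polynomial is the largest norm of a coefficient.

Fix $\mu$ as in Theorem~\ref{T}, on $X=G/\Gamma$. Let $S$ be its stabilizer and let
\[
V=\{v\in R: u(v)\in S\}.
\]
An element $g$ near $1$ can be written $g=\ub(c)a(s)u(b)$. If $1+cv$ is invertible, then
\begin{equation}\label{shear}
u(v)g=\ub\Big(\frac{c}{1+cv}\Big)\,a\big(s(1+cv)\big)\,u\big(b+\omega_g(v)\big),
\qquad \omega_g(v)=\frac{v}{s^2(1+cv)} .
\end{equation}
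For a sequence $g_n$ we write $c_n,s_n,\omega_n$.

\subsubsection*{Curves and multipliers}
Let $\cA$ be the group of additive polynomials $\gamma=\sum v_it^{p^i}\in R[t]$ with $\gamma(k)\subset V$. Let $\cA_D$ be its part of degree at most $D$. These groups are stable under the substitutions $t\mapsto xt$, $x\in k$. The set
\[
\cR=\{\lambda\in R:\lambda\cA\subset\cA\}
\]
is a closed subring of $R$. We call its primitive idempotents \emph{blocks}, and identify a block with its support in $\{1,\dots,r\}$. Thus $\cA=\bigoplus_e e\cA$.

\begin{proposition}\label{field}
For each block $e$, the ring $e\cR$ is a field.
\end{proposition}

\begin{proof}
Let $z\in\cR$. Let $\epsilon$ be the idempotent of $R$ with the same support, and $z'$ the inverse of $z$ in $\epsilon R$. Put $Z=\cA_D\cap\epsilon R[t]$. Lemma~\ref{A2} gives $zZ=Z$. For $\gamma\in\cA_D$ we have $z\gamma\in Z=z^2Z$, hence $z'\gamma\in Z$. So $z'$ and $\epsilon=zz'$ belong to $\cR$.
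\end{proof}

A block is \emph{active} if $e\cA\ne0$. A coordinate which vanishes on all of $\cA$ is a block by itself, so no coordinate of an active block vanishes on $e\cA$.

For each active block we choose $\gamma_e\in e\cA$ with integral coefficients, such that every coordinate $j\in e$ of $\gamma_e$ is non-zero. A sum of polynomials $\gamma(t^{p^n})$, with widely spaced $n$, will do. The degree $\nu_j$ of the $j$-th coordinate is a power of $p$. Put
\[
\iota(t)=(t^{\nu_j})_{j\in e},\qquad F=\iota(k^p),\qquad \|x\|=\max_{j\in e}|x_j|^{1/\nu_j}.
\]
Then $\iota:k\to eR$ is a field embedding, $eR$ has finite dimension over $F$, and $\|\iota(t)x\|=|t|\,\|x\|$. Let $Y\subset V$ be the closure of $\{\gamma(1):\gamma\in e\cA\}$. It is stable under $e\cR$, and $e\cA$ consists of all additive polynomials with values in $Y$. We usually omit $e$ from the notation.

\subsubsection*{Chains}
A \emph{chain} is an increasing sequence of compact subgroups of $V$. Fix an active block $e$ and an integer $D\ge1$, and put $N=D\max_j\nu_j$.

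For $m\ge0$, let $\cM_m$ consist of the power series over $eR$, in finitely many variables and without constant term, such that each coefficient $v$ of total degree $i$ satisfies
\begin{equation}\label{box}
|v_j|\le q^{\,m(D\nu_j-i)_+}\qquad(j\in e).
\end{equation}
Here $x_+=\max(x,0)$. Put
\[
\cB_m=\cA_N\cap\cM_m,\qquad W^l_m=\{\gamma(\theta^l):\gamma\in\cB_m\},\qquad Y_m=\{v\in Y:\|v\|\le q^m\}.
\]
From now on, ``chain'' means one of the countably many sequences $(W^l_m)_m$ and $(Y_m)_m$ obtained as $e$, $D$ and $l\ge0$ vary.

\subsubsection*{Generic points}
Let $D_*$ be the degree of the polynomial in \eqref{star}, and let $V_*$ be the closure of $\{\gamma(1):\gamma\in\cA_{D_*}\}$. Lemma~\ref{A1} gives $E\subset V_*\subset V$, so $u(V_*)$ is ergodic.

A point $x$ is \emph{generic} if, for every $f\in C_c(X)$, the mean of $f(u(v)x)$ over $\{v\in V_*:|v|\le q^m\}$ tends to $\mu(f)$. By the reverse martingale theorem almost every point is generic. The set of generic points is $u(V)$-invariant.

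\subsubsection*{Definition}
A compact set $\Omega$ of generic points is \emph{good} if it has the following property. For every chain $(W_m)$ and every $\eta>0$ there is a compact set $Q$ of generic points such that, for all $x\in\Omega$ and all $m$, the proportion of $w\in W_m$ with $u(w)x\notin Q$ is at most $\eta$.

An \emph{approach} is a sequence $g_n\to1$ for which there are a good set $\Omega$ and points $x_n$ with $x_n,g_nx_n\in\Omega$. An active block $e$ is \emph{hyperbolic} if some approach has $ec_n\neq0$ for all $n$.

By Lemma~\ref{B2}, good sets have measure as close to $1$ as we please. Our aim is the following statement.

\begin{proposition}\label{local}
There are a set $\Omega^*$ of positive measure and a compact open subgroup $K$ of $G$ such that $g\in S$ whenever $g\in K$ and $x,gx\in\Omega^*$.
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{T}]
Some $K$-orbit meets $\Omega^*$ in a set of positive measure, and this set lies in one orbit $Sx$. By ergodicity $\mu(Sx)=1$.

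Let $y\in X$, and let $K'$ be a compact open subgroup acting freely on $K'y$. The orbits of $S\cap K'$ in $Sx\cap K'y$ all have the same positive measure. They are therefore finite in number, and $Sx\cap K'y$ is compact. Hence $Sx$ is closed.
\end{proof}

\section{Propositions}\label{S3}

Throughout this section $e$ is an active block. We pass to subsequences freely.

Fix $D$. Let $[\,\cdot\,]$ denote truncation in total degree at most $N$. Let $\cL$ denote the polynomials over $eR$ of degree at most $N$, without constant term, whose values at $k$-points lie in $V$. Expanding $\omega_g(f)$ as a power series, put
\[
\delta_m(g)=\sup_f\ \mathrm{dist}\big([\omega_g(f)],\cL\big),
\qquad
\rho_m(g)=\max_{j\in e}|c_j|\,q^{mD\nu_j}.
\]
The supremum is over all finite sums $f=\sum_i\gamma_i(t_i)$ with $\gamma_i\in\cB_m$.

\begin{proposition}[Bounded degree]\label{P1}
Let $(g_n)$ be an approach. If $\rho_{m_n}(g_n)\to0$, then $\delta_{m_n}(g_n)\to0$.
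\end{proposition}

\begin{proof}
\emph{One polynomial realizes the supremum.} Let $\tau$ be the substitution $t\mapsto\varpi t$. The group $\cB_m/\tau\cB_m$ embeds in the corresponding quotient for all one-variable polynomials of degree at most $N$ in $\cM_m$. So its order is at most $p^d$, with $d$ independent of $m$.

Lift a spanning family over $\mathbf F_p$ to $\gamma_1,\dots,\gamma_d$, and put $f_m=\sum\gamma_i(t_i)$. By successive approximation and additivity, every element of $\cB_m$ is $\sum\gamma_i(x_it)$ with $x_i\in O$. Thus every $f$ in the supremum comes from $f_m$ by a linear substitution with coefficients in $O$. Such a substitution preserves $\cL$, commutes with truncation, and does not increase norms. Hence $f_m$ realizes $\delta_m(g)$. We also note that
\[
f_m(\theta^lO^d)=W^l_m,\qquad [W_m^{l+1}:W_m^l]\le p^d .
\]

\emph{The distance grows by bounded factors.} We have $\tau^N\cB_{m+1}\subset\cB_m$. Therefore
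\begin{equation}\label{nojump}
\delta_{m+1}(g)\le q^{N^2}\delta_m(g).
\end{equation}

\emph{The truncation error is small.} For $x,i,i'\ge0$ one has
\[
(x-i)_++(x-i')_+-x\le(x-i-i')_+ .
\]
Write $\rho=\rho_m(g)$. By induction on $h$, the coefficients of $c^hf_m^{h+1}$ satisfy \eqref{box} with the right side multiplied by $\rho^h$. In particular those of degree greater than $N$ have norm at most $\rho^h$. Now $\omega_g(f_m)=s^{-2}\sum_{h\ge0}(-c)^hf_m^{h+1}$. So for $g$ near $1$ and $\rho q^{lN}<1$ we have $\omega_g(f_m)\in\cM_m$, and on $\theta^lO^d$
\begin{equation}\label{tail}
|cf_m|\le\rho\, q^{lN},\qquad \big|\omega_g(f_m)-[\omega_g(f_m)]\big|\le\rho\, q^{2lN}.
\end{equation}

\emph{Conclusion.} Suppose that $\delta_{m_n}(g_n)\ge\eta>0$ for all $n$. We may take $\eta\le q^{-N^2}$. Clearly $\delta_0(g_n)\to0$. Let $m\le m_n$ be the first index with $\delta_m(g_n)\ge\eta$. Then $\delta_m(g_n)\le1$ by \eqref{nojump}, and $\rho_m(g_n)\to0$. Write
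\[
[\omega_n(f_m)]=f'_n+\phi_n,\qquad f'_n\in\cL,\quad |\phi_n|=\delta_m(g_n).
\]
We may assume that $\phi_n\to\phi$. Then $\mathrm{dist}(\phi,\cL)\ge\eta$.

Since $|\phi_n|\le1$, the polynomial $f'_n$ lies in $\cM_m$. Its components, in the sense of Lemma~\ref{A1}, lie in $\cA$. They lie in $\cB_m$, because the bound \eqref{box} decreases with $i$. Hence $f'_n(\theta^lO^d)\subset W_m^{lN}$.

Let $\Delta$ be a ball in $k^d$, and choose $l$ with $\Delta\subset\theta^lO^d$. We apply Lemma~\ref{B3} to
\[
f_m(\Delta)\subset W^l_m\subset W_m^{lN}.
\]
For $w\in f_m(\Delta)$ we choose $t\in\Delta$ with $w=f_m(t)$ and put $w'=f'_n(t)$. By \eqref{tail}, $1+c_nw=1+o(1)$ and $\omega_n(w)-w'=\phi(t)+o(1)$, uniformly in $w$. So for some $t\in\Delta$, two generic points differ by $u(\phi(t))$. Lemma~\ref{B1} gives $\phi(t)\in V$.

As $\Delta$ is arbitrary and $V$ is closed, $\phi\in\cL$. This is a contradiction.
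\end{proof}

\begin{proposition}[Scalars]\label{P2}
If $e$ is hyperbolic, then $F\subset e\cR$.
\end{proposition}

\begin{proof}
Take an approach with $ec_n\ne0$. Define $h=h_n\to\infty$ by $q^{-h-1}<\|ec_n\|\le q^{-h}$. We may assume that $\iota(\theta^h)c_n$ has a non-zero limit. Then
\[
c_n\gamma_e(\theta^ht)\longrightarrow z\,\iota(t)
\]
coefficientwise, for some non-zero $z\in eR$.

Let $\gamma\in e\cA$ have integral coefficients and degree $D_0$. Consider the power series
\[
\Psi_n=\omega_n\big(\gamma_e(\theta^ht_1)+\gamma(t_2)\big).
\]
We have
\begin{equation}\label{diff}
\omega_g(v+w)-\omega_g(v)=\frac{w}{s^2(1+cv)(1+cv+cw)}.
\end{equation}
So the part of $\Psi_n$ which involves $t_2$ converges coefficientwise to
\[
\Psi=(e+z\iota(t_1))^{-2}\gamma(t_2).
\]

We claim that each component $\Psi_\alpha$ belongs to $\cA$. Here $\alpha=(\alpha_1,\alpha_2)$ is not divisible by $p$, and $\alpha_2\ge1$. Put
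\[
M=3(\alpha_1+\alpha_2),\qquad D=2MD_0,\qquad m=\lfloor h/(D+1)\rfloor .
\]
For this $D$ we have $\rho_m(g_n)\le q^{-m}\to0$. Both $\gamma_e(\theta^{m(D-1)}t)$ and $\gamma(\theta^{mM}t)$ belong to $\cB_m$. Indeed $(D-1)i\le D\nu_j-i$ for $i\le\nu_j$, and $Mi\le D-i$ for $i\le D_0$.

Put $h'=h-m(D-1)$, so that $h'\le3m$ for large $n$. By Proposition~\ref{P1} and Lemma~\ref{A1}, the $\alpha$-component of $[\Psi_n(\varpi^{h'}t_1,\theta^{mM}t_2)]$ is within $o(1)$ of $\cA_N$. This component is
\[
[\Psi_n]_\alpha\big(\theta^{\,mM\alpha_2-h'\alpha_1}t\big),
\]
and the exponent is non-negative. Undoing the substitution does not increase norms, so $[\Psi_n]_\alpha$ is within $o(1)$ of $\cA_N$. In the limit $[\Psi]_\alpha\in\cA$. The monomials of $\Psi$ which contribute to $\Psi_\alpha$ have degree at most $(\alpha_1+\alpha_2)D_0\le N$. So $[\Psi]_\alpha=\Psi_\alpha$, and the claim follows.

When $|z\iota(t_1)|<1$, the series $\Psi$ converges for every $t_2\in k$. By the claim its sum lies in $V$. Every element of $e\cA$ becomes integral after rescaling $t$, so $(e+z\iota(t))^{-2}\in e\cR$ for all small $t$. By Proposition~\ref{field},
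\[
(e+z\iota(t))^2\in e\cR\qquad\text{for all small }t .
\]
If $p$ is odd, comparing $t$ and $-t$ gives $z\iota(t)\in e\cR$. If $p=2$, subtracting $e$ gives $z^2\iota(t^2)\in e\cR$. In both cases $z^p\iota(t^p)\in e\cR$ for all small $t$. Taking quotients in this field gives $F\subset e\cR$.
\end{proof}

\begin{proposition}\label{P3}
Let $(g_n)$ be an approach with $ec_n=0$ for all $n$. Then $s_n^2\,e\cA_{D_*}=e\cA_{D_*}$ for large $n$.
\end{proposition}

\begin{proof}
We may assume $D_*\ge1$. Take $D=2D_*$. Here $\rho_m(g_n)=0$, so Proposition~\ref{P1} applies to every sequence $m_n$. Hence $\sup_m\delta_m(g_n)\le1$ for large $n$.

Fix such an $n$ and an integral $\gamma\in e\cA_{D_*}$. Since $\gamma(\theta^mt)\in\cB_m$, Lemma~\ref{A1} shows that $s_n^{-2}\gamma(\theta^mt)$ is within $1$ of $\cA_N$. So $s_n^{-2}\gamma$ is within $q^{-m}$ of $\cA_N$, for every $m$. Thus $s_n^{-2}e\cA_{D_*}\subset e\cA_{D_*}$, and Lemma~\ref{A2} gives equality.
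\end{proof}

For the rest of this section $e$ is hyperbolic. Then $e\cR$ is a finite extension of $F$, and $Y$ is a vector space over it. The absolute values $|x_j|^{1/\nu_j}$ agree on $F$, hence on $e\cR$. So $\|\lambda x\|=\|\lambda\|\,\|x\|$ for $\lambda\in e\cR$ and $x\in eR$. Moreover $Y$ contains a unit $w_0$ of $eR$, namely $\gamma_e(t)$ for large $t$. Put
\[
C=\{c\in eR:\ w/(e+cw)\in Y\text{ for all small }w\in Y\}.
\]
Composing these maps, and conjugating them by scalars, shows that $C$ is a vector space over $e\cR$.

Let $c\in C$. Expanding at $0$ gives $cw^2\in Y$ for all $w\in Y$. Thus multiplication by $w_0^2$ embeds $C$ in $Y$, and
\begin{equation}\label{dim}
\dim_{e\cR}C\le\dim_{e\cR}Y .
\end{equation}
The map $w\mapsto w/(e+cw)$ is rational over $F$, so it sends $Y$ into $Y$ wherever it is defined. Differentiating gives $(e+cw)^{-2}Y\subset Y$. Hence
\begin{equation}\label{levi}
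(e+cw)^2\in e\cR\qquad\text{if $c\in C$, $w\in Y$ and $e+cw\in(eR)^\times$.}
\end{equation}

\begin{proposition}[A diagonal element]\label{P4}
Let $e$ be hyperbolic.
\begin{enumerate}
\item Let $(g_n)$ be an approach, and let $T_n\in F$ satisfy $\|T_n\|\to\infty$ and $T_nc_n\to c$. Then $c\in C$.
\item The group $S$ contains an element $a(\sigma)u(\phi)$ of $\SL_2(eR)$ with $e\sigma^2\in e\cR$ and $\|e\sigma^2\|>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi$ be an $F$-linear projector of $eR$ with kernel $Y$, and let $\mathrm{Nm}:eR\to F$ be the algebra norm. The maps
\[
\Phi_n(w)=\mathrm{Nm}(e+c_nw)\,\pi(\omega_n(w)),\qquad w\in Y,
\]
are polynomial over $F$, of bounded degree and without constant term. They tend to $\pi|_Y=0$.

We claim that the polynomials $\Phi_n(T_n\,\cdot)$ are bounded. Suppose that their norms tend to infinity. As the degree is bounded, there are $T'_n\in F$ with $\|T'_n\|\to\infty$ and $T'_n/T_n\to0$ such that $\Phi_n(T'_n\,\cdot)$ has a non-zero limit $\Phi$. Since $T'_nc_n\to0$, we have $\pi\omega_n(T'_nw)\to\Phi(w)$ locally uniformly.

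Let $\Delta$ be a ball in $Y$. Apply Lemma~\ref{B3} to $T'_n\Delta\subset Y_m$, with $w'=(1-\pi)\omega_n(w)$. Here $q^m/\|T'_n\|$ is bounded, and large enough that $w'\in Y_m$. With Lemma~\ref{B1}, we find that $\Phi(\Delta)$ meets $V$. Hence $\Phi(Y)\subset V$.

For $w\in Y$, the map $t\mapsto\Phi(\iota(t^p)w)$ is a polynomial in $t\in k$ with values in $V\cap eR$. By Lemma~\ref{A1} its values lie in $Y$. They also lie in the image of $\pi$. So $\Phi=0$, a contradiction. This proves the claim.

Divide $\Phi_n(T_nw)$ by $T_n$ and pass to the limit. We get $\pi(w/(e+cw))=0$ for small $w$, which is (1).

For (2), take an approach with $ec_n\ne0$ and choose $T_n$ so that $c\neq0$. Let $\Delta\subset Y$ be a small ball around a large $F$-multiple of $w_0$. For $w\in\Delta$, the element $1+cw$ is invertible and $\|cw\|>1$. By the claim, $\pi\omega_n$ is uniformly bounded on $T_n\Delta$.

Apply Lemma~\ref{B3} as before, now to $T_n\Delta$. We obtain two generic points which differ by $a(\sigma)u(\phi)$, where $\sigma=1+cw$, $w\in\Delta$ and $\phi\in eR$. By \eqref{levi}, $\sigma^2\in\cR^\times$, so $\sigma^2V_*=V_*$. Lemma~\ref{B1} gives $a(\sigma)u(\phi)\in S$.
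\end{proof}

\begin{proposition}[The opposite group]\label{P5}
Let $e$ be hyperbolic, and suppose that the element in Proposition~\ref{P4}(2) is diagonal. Then $\ub(C)\subset S$.
\end{proposition}

\begin{proof}
Write $a=a(\sigma)$ and $\lambda=e\sigma^2$. Let $O_e$ be the unit ball of $eR$. Fix $l\ge1$ and let $n\ge l$. Let $K$ be the principal congruence subgroup of level $\lambda^{-n}$ on $eR$ and level $\varpi^n$ on $(1-e)R$. Put
\[
B=K\cap a^lKa^{-l},\qquad B'=a^{-l}Ba^l,\qquad J=O_e/\lambda^{-l}O_e .
\]
The maps $g\mapsto\lambda^ng_{21}$ and $g\mapsto\lambda^ng_{12}$ induce isomorphisms $K/B\simeq J$ and $K/B'\simeq J$. Let $\bar C$ and $\bar Y$ be the images in $J$ of $C\cap O_e$ and $Y\cap O_e$. Their orders are the moduli of $\lambda^l$ on $C$ and on $Y$. So $|\bar C|\le|\bar Y|$ by \eqref{dim}.

Let $\vol$ be a $G$-invariant Radon measure on $X$. For a compact subgroup $H$, let $\mu_H=\int_Hg\mu\,dg$. If $H$ is open, $\mu_H$ has density $\psi_H(x)=\mu(Hx)/\vol(Hx)$. For $\mu$-almost every $x$, the formula
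\[
P_x(g)=\frac{\psi_B(gx)}{|J|\,\psi_K(x)},\qquad g\in K/B,
\]
defines a probability vector on $J$. Define $P'_x$ in the same way with $B'$. Averaging over $K$ gives
\[
\int\log\frac{\psi_B}{\psi_K}\,d\mu=\log|J|-\int\Ent(P_x)\,d\mu(x),
\]
where $\Ent$ is the Shannon entropy and the integrals converge absolutely. The same formula holds for $B'$.

Since $a\in S$, we have $\psi_B\circ a^l=\psi_{B'}$. Hence
\[
\Big(\log\frac{\psi_B}{\psi_K}\Big)\circ a^l-\log\frac{\psi_{B'}}{\psi_K}=\log\psi_K-(\log\psi_K)\circ a^l .
\]
An integrable coboundary has integral zero, as one sees by truncating $\log\psi_K$. The vector $P'_x$ is $\bar Y$-invariant, because $u(Y)\subset S$. Therefore
\begin{equation}\label{ent}
\int\Ent(P_x)\,d\mu=\int\Ent(P'_x)\,d\mu\ \ge\ \log|\bar Y|\ \ge\ \log|\bar C| .
\end{equation}

Let $\Omega$ be a good set. For large $n$, every $g\in K$ with $g\Omega\cap\Omega\neq\emptyset$ has its class modulo $B$ in $\bar C$. Otherwise we would get an approach for which $\lambda^nc_n$ has a limit outside $C$. Choose $T_n\in F$ so that $\lambda^n/T_n$ converges in $(e\cR)^\times$. Then $T_nc_n$ has a limit outside $C$, against Proposition~\ref{P4}(1).

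So for large $n$, the $g\in K/B$ for which $Bgx$ meets $\Omega$ lie in a single coset of $\bar C$. The mass of $P_x$ outside that coset is at most $\mu(Kx\setminus\Omega)/\mu(Kx)$, whose integral is $\mu(X\setminus\Omega)$. We can make this as small as we like. Thus, as $n\to\infty$, the vector $P_x$ concentrates on one coset of $\bar C$, in $\mu$-probability.

A probability vector on such a coset has entropy at most $\log|\bar C|$, with equality only if it is uniform. By \eqref{ent} and compactness of the simplex, the distance from $P_x$ to the set of uniform vectors on cosets of $\bar C$ tends to $0$ in probability. It follows that, for $c\in C\cap O_e$,
\[
\ub(\lambda^{-n}c)\mu_B-\mu_B\longrightarrow0\quad\text{in total variation.}
\]

Apply $a^{-n}$. We find that $\ub(c)\mu_{H_n}-\mu_{H_n}\to0$, where $H_n=a^{-n}Ba^n$. The groups $H_n$ decrease to $H=\ub(\lambda^{-l}O_e)$, so $\ub(c)\mu_H=\mu_H$. Letting $l\to\infty$ gives $\ub(C\cap O_e)\subset S$. Conjugating by powers of $a$ gives $\ub(C)\subset S$.
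\end{proof}

\section{Proof}\label{S4}

We now prove Proposition~\ref{local}.

\begin{proof}
For $v\in R$, replacing $\mu$ by $u(v)\mu$ changes neither $V$ nor the chains. It translates the good sets. It conjugates the approaches by $u(v)$, which preserves lower left entries. So it changes neither the hyperbolic blocks nor the truth of the proposition.

For a hyperbolic block $e$, the element of Proposition~\ref{P4}(2) becomes diagonal after conjugation by some $u(v)$ with $v\in eR$, because $e\sigma^2-e$ is a unit of $eR$. Do this in each hyperbolic block. By Proposition~\ref{P5}, we may then assume that $\ub(C_e)\subset S$ for every hyperbolic block $e$, where $C_e$ is its space $C$.

In each such block choose an $F$-linear complement $C'_e$ of $C_e$ in $eR$. Let $\mathrm{pr}$ be the projector of $R$ onto $\bigoplus C_e$ which kills the $C'_e$ and the other blocks. Let $C_0$ be the product of the unit balls of the $C_e$, with the maximum of the norms $\|\cdot\|$.

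Take a good set $\Omega$ with $\mu(\Omega)>1/2$. Let $\Omega^*$ be the set of $x$ such that $\ub(c)x\in\Omega$ for more than half of the $c\in C_0$. Since $\ub(C_0)\subset S$, Fubini's theorem gives $\mu(\Omega^*)>0$. Suppose, for a contradiction, that there are $g_n\to1$ outside $S$, and points $x_n$ with $x_n,g_nx_n\in\Omega^*$.

We first make these pairs transverse. Write $g=g_n$. For $c\in C_0$, the $\ub$-coordinate of $g\ub(-c)$ is
\[
\xi(c)=\frac{g_{21}-cg_{22}}{g_{11}-cg_{12}} .
\]
As $n\to\infty$, the map $c\mapsto c+\mathrm{pr}\,\xi(c)$ tends to $0$ uniformly on $C_0$, and so does its Lipschitz constant. For large $n$, therefore, $c\mapsto c'=-\mathrm{pr}\,\xi(c)$ is an isometry of $C_0$. It permutes the balls of each radius, so it preserves Haar measure.

Hence there is $c\in C_0$ such that $\ub(c)x_n$ and $\ub(c')g_nx_n$ both lie in $\Omega$. Replace $g_n$ by $\ub(c')g_n\ub(-c)$. The new sequence is an approach, lies outside $S$, and satisfies $\mathrm{pr}(c_n)=0$.

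Next, $ec_n=0$ for every active block $e$ and all large $n$. If $e$ is not hyperbolic, this holds by definition. Let $e$ be hyperbolic, and suppose that $ec_n\ne0$ infinitely often. For suitable $T_n\in F$, a subsequence of $T_nc_n$ has a non-zero limit. This limit lies in $C'_e$, and it lies in $C_e$ by Proposition~\ref{P4}(1). That is impossible.

The group $V_*$ is supported on the active blocks. So for large $n$ we have $g_nu(v)g_n^{-1}=u(s_n^2v)$ for $v\in V_*$, and $s_n^2V_*=V_*$ by Proposition~\ref{P3}. Since $g_n$ maps a generic point to a generic point, Lemma~\ref{B1} gives $g_n\in S$. This is the required contradiction.
\end{proof}

\appendix

\section{Polynomials with values in a closed subgroup}

A power series $f$ without constant term can be written uniquely as $\sum_\alpha f_\alpha(t^\alpha)$. Here $\alpha$ runs over the multi-indices not divisible by $p$, and each $f_\alpha$ is an additive series in one variable. We call the $f_\alpha$ the \emph{components} of $f$.

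\begin{lemma}\label{A1}
Let $f\in R[t_1,\dots,t_d]$ satisfy $f(0)=0$ and $f(k^d)\subset V$. Then every component of $f$ lies in $\cA$.
\end{lemma}

\begin{proof}
Fix a non-trivial character $\psi$ of $k$, and let $\chi$ be a character of $R$ trivial on $V$. There are $b_\alpha\in k$ with $\chi(f_\alpha(x))=\psi(b_\alpha x)$ for all $x\in k$. Put $Q=\sum b_\alpha t^\alpha$. Then $\psi\circ Q=1$. By duality it suffices to show that $Q=0$.

Suppose not, and let $\alpha$ be the lexicographically largest exponent of $Q$. Choose positive integral weights $n=(n_i)$ for which $\alpha$ is the only exponent of maximal weight. We can arrange that $p\nmid n\cdot\alpha$: multiply $n$ by a large multiple of $p$, and add $1$ in a position $i$ with $p\nmid\alpha_i$.

The polynomial $Q_1(t)=Q(t^{n_1},\dots,t^{n_d})$ then has degree prime to $p$. By Hensel's lemma, for large $t_0$ it maps $t_0(1+\varpi O)$ onto $Q_1(t_0)(1+\varpi O)$. So $\psi$ is trivial on balls of arbitrarily large radius, which is absurd.
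\end{proof}

\begin{lemma}\label{A2}
Let $\epsilon$ be an idempotent of $R$. Let $Z\subset\epsilon R[t]$ be a closed group of polynomials of bounded degree without constant term, and suppose that $\tau Z=Z$, where $\tau$ is the substitution $t\mapsto\varpi t$. If $z\in(\epsilon R)^\times$ and $zZ\subset Z$, then $zZ=Z$.
\end{lemma}

\begin{proof}
Let $Z_1$ and $Z'_1$ be the unit balls of $Z$ and of the closed subgroup $Z'=zZ$. The indices $[Z_1:\tau Z_1]$ and $[Z'_1:\tau Z'_1]$ are the moduli of $\tau^{-1}$ on $Z$ and $Z'$. They are equal, since $z$ commutes with $\tau$. So the injection $Z'_1/\tau Z'_1\to Z_1/\tau Z_1$ is onto. By iteration $Z_1=Z'_1+\tau^nZ_1$ for all $n$. Hence $Z_1=Z'_1$, and $Z=Z'$.
\end{proof}

\section{Generic points}

These lemmas are versions, suited to our setting, of standard steps in \cite{Ra91,MT94}.

\begin{lemma}\label{B1}
Let $g\in G$ and $\lambda\in R^\times$. Suppose that $\lambda V_*=V_*$ and that $gu(v)g^{-1}=u(\lambda v)$ for $v\in V_*$. If $x$ and $gx$ are generic, then $g\in S$.
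\end{lemma}

\begin{proof}
There is an integer $l$ such that $\lambda$ maps the ball of radius $q^m$ in $V_*$ onto a subgroup of the ball of radius $q^{m+l}$, of index at most a constant $M$ independent of $m$. Comparing the means of a non-negative function at $x$ and at $gx$ gives $g\mu\le M\mu$. The measure $g\mu$ is $u(V_*)$-invariant, so ergodicity gives $g\mu=\mu$.
\end{proof}

\begin{lemma}\label{B2}
For every $\varepsilon>0$ there is a good set of measure greater than $1-\varepsilon$.
\end{lemma}

\begin{proof}
The means over the terms of a chain form a reverse martingale. Let $Q$ be a compact set of generic points. By Doob's inequality, the set of $x$ at which some mean of $1_{X\setminus Q}$ exceeds $1/i$ has measure at most $i\,\mu(X\setminus Q)$. For each chain and each $i\ge1$, choose $Q$ so that these bounds have sum less than $\varepsilon$. Remove the exceptional sets and the non-generic points, and take a large compact subset of what remains.
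\end{proof}

\begin{lemma}\label{B3}
Let $(g_n)$ be an approach. Let $W_n\subset W'_n$ be terms of two fixed chains, possibly the same, with $[W'_n:W_n]$ bounded. Let $A_n\subset W_n$ have relative measure at least $\eta>0$. Suppose that to each $w\in A_n$ is attached $w'\in W'_n$, so that the pairs
\[
\big(1+c_nw,\ \omega_n(w)-w'\big)
\]
stay in a fixed compact subset of $R^\times\times R$.

Then one can choose $w_n\in A_n$ so that the corresponding pairs have a limit point $(\sigma,\phi)$ for which $a(\sigma)u(\phi)$ maps some generic point to a generic point.
\end{lemma}

\begin{proof}
Let $x_n$ and $y_n=g_nx_n$ lie in a good set. Let $\beta>0$ bound $|\omega_n(w)-w'|$. By \eqref{diff} there is $M\ge1$ such that, for $w_1,w_2\in A_n$,
\[
|w_1-w_2|\le M\max(\beta,|w'_1-w'_2|).
\]

Let $I_n$ be the number of balls of radius $M\beta$ in $W_n$. At least $\eta I_n$ of them meet $A_n$; choose a point $w\in A_n$ in each. The corresponding $w'$ lie in distinct balls of radius $\beta$ of $W'_n$. The number of balls of radius $\beta$ in $W'_n$ is at most $M'I_n$, for a constant $M'$.

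Take $\eta'<\eta/(1+M')$. Let $Q$ be a compact set of generic points as in the definition of a good set, for both chains and for $\eta'$. Enlarge $Q$ so that it is invariant under $u(v)$ for all $v\in V$ with $|v|\le M\beta$. Among the chosen points, at most $\eta'I_n$ have $u(w)y_n\notin Q$, and at most $\eta'M'I_n$ have $u(w')x_n\notin Q$. So for some chosen $w_n$, both $u(w_n)y_n$ and $u(w'_n)x_n$ lie in $Q$.

By \eqref{shear}, the elements $u(w_n)g_nu(-w'_n)$ converge along a subsequence to $a(\sigma)u(\phi)$. Compactness of $Q$ finishes the proof.
\end{proof}

\end{document}
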